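\documentclass[11pt, reqno]{amsart}
\usepackage{amsthm,amssymb}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem*{definition*}{Definition}
\newtheorem*{examples}{Examples}
\newtheorem*{remarks}{Remarks}
\numberwithin{equation}{section}

\newcommand{\Rd}{\mathbb R^d}
\newcommand{\EE}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\dist}{{\rm dist}}
\newcommand{\rn}[1]{\|#1\|_{\mathsf R}}

\begin{document}

\title[Characterization of admissible drifts]{A characterization of admissible measure-valued drifts of symmetric $\alpha$-stable process and of Brownian motion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which measures on $\Rd$, $d\geq2$, can serve as drifts of the symmetric $\alpha$-stable process, $1<\alpha\leq2$. Call a measure admissible if, after multiplication by a strictly positive density, every vector measure dominated by it is the drift of a weakly solvable SDE. We prove that a measure charging no polar set is admissible if and only if it charges no set that is removable for Lipschitz $\alpha$-harmonic functions. For $\alpha<2$ this is a square Dini condition on the densities of the measure. For Brownian motion and the surface measure of a set, it is the rectifiability of the set. To prove sufficiency, we construct a Feller process for every finite drift measure whose Riesz transform has small $L^2$ norm; this goes beyond the Kato class and the weakly form-bounded singularities. Necessity is deduced from the positivity of occupation densities.
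\end{abstract}

\maketitle

\section{Introduction and main results}

Throughout, $Z_t$ is the rotationally invariant L\'evy process in $\Rd$, $d\geq2$, with generator $-A$, where $A:=(-\Delta)^{\frac\alpha2}$ and $1<\alpha\leq2$. In particular, Brownian motion is included. Given a Radon measure $\sigma\geq0$ and a Borel vector field $h$ with $|h|\leq1$, we study the SDE with drift $b=h\sigma$,
\begin{equation}\label{sde}
X_t=x-\int_0^t h(X_r)\,dL_r+Z_t,\qquad t\geq0,
\end{equation}
where $L$ is the local time of $X$ on $\sigma$. For $b\in L^1_{\rm loc}$ one takes $\sigma=|b|dx$ and $dL_t=|b(X_t)|dt$.

Fix an even function $0\leq\varphi\in C_c^\infty$ with integral $1$, supported in the unit ball. Put $\varphi_\varepsilon:=\varepsilon^{-d}\varphi(\cdot/\varepsilon)$ and $\nu_\varepsilon:=\nu*\varphi_\varepsilon$. A \emph{weak solution} to \eqref{sde} is a triple $(X,Z,L)$ of adapted processes on a filtered probability space that satisfies \eqref{sde}. Here $Z$ starts at $0$ and has increments independent of the past, while $L$ is continuous and non-decreasing, and
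\begin{align}
&L_t=\lim_{\varepsilon\downarrow0}\int_0^t\sigma_\varepsilon(X_r)\,dr\quad\text{in probability, for every }t\geq0,\tag{$L_1$}\label{L1}\\
&\int_0^\infty\one_N(X_r)\,dL_r=0\quad\text{a.s.\ whenever }\sigma(N)=0.\tag{$L_2$}\label{L2}
\end{align}
Condition \eqref{L2} ensures that the equation does not depend on the version of $h$.

Kinzebulatov and Madou \cite{KM} ask how singular a drift without any special structure can be. For potentials the corresponding question has a classical answer. By the Revuz correspondence, a Radon measure defines a continuous additive functional exactly when it charges no polar set \cite{FOT}. For drifts the theory has advanced through a sequence of sufficient conditions: Lebesgue classes \cite{PP}, measures on smooth hypersurfaces when $\alpha=2$ \cite{Po}, the Kato class \cite{BC,CW,KS}, and the weakly form-bounded class \cite{K1,K2,KM}. The last one is listed in the recent paper \cite{KY} as the largest class of spatial singularities accessible by the perturbative method.

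A drift can fail to produce a process for two reasons. It can be too strong, as happens for skew Brownian motion with a large coefficient \cite{HS} or for a large attracting Hardy drift \cite{KY}. It can also be distributed in space in such a way that no reduction of its strength helps. The next definition isolates the second obstruction.

\begin{definition*}
A Radon measure $\sigma$ is \emph{admissible} if there is a Radon measure $\sigma'$ with the same null sets such that \eqref{sde}, with $\sigma'$ in place of $\sigma$, has a weak solution for every Borel $h$ with $|h|\leq1$ and every $x\in\Rd$.
\end{definition*}

We characterize admissible measures. The part played by polar sets in the Revuz correspondence is taken over by removable sets. A compact set $E$ is \emph{removable} if every $u\in L^1\big((1+|y|)^{-d-\alpha}dy\big)$ that is Lipschitz in a neighbourhood $U$ of $E$ and satisfies $Au=0$ in $U\setminus E$ also satisfies $Au=0$ in $U$.

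Set
$$s:=d-\alpha+1,\qquad R(z):=\frac{z}{|z|^{s+1}},\qquad R_\varepsilon:=R\,\one_{|z|>\varepsilon}.$$
Denote by $\rn\sigma$ the least $\delta\in[0,\infty]$ such that
$$\sigma(B(y,r))\leq\delta r^s,\qquad \|R_\varepsilon*(f\sigma)\|_{L^2(\sigma)}\leq\delta\|f\|_{L^2(\sigma)}\qquad\text{for all }y,r,\varepsilon,f.$$
This quantity is monotone, homogeneous of degree one in $\sigma$, and invariant under $\sigma\mapsto r^{-s}\sigma(r\,\cdot)$. By theorems of Tolsa, Volberg and Prat, $E$ is removable if and only if it supports no $\nu\neq0$ with $\rn\nu<\infty$ (Appendix \ref{appB}).

\begin{examples}
1.~Let $b$ be weakly form-bounded, i.e.\ $\||b|^{\frac12}(\lambda+A)^{-\frac{\alpha-1}{2\alpha}}\|_{2\to2}\leq\sqrt\delta$. The kernel of $(\lambda+A)^{-\frac{\alpha-1}\alpha}$ dominates $c|z|^{-s}$ for $|z|\leq2\lambda^{-1/\alpha}$. Hence $\rn{\one_B|b|dx}\leq C\delta$ for every ball $B$ of radius $\lambda^{-1/\alpha}$. The same holds for weakly form-bounded measures, and so for the Kato class.

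2.~Let $\alpha<2$, $\beta\geq0$, and let $\sigma$ be a Cantor measure with $\sigma(B(y,r))\asymp r^s(\log\frac1r)^{-\beta}$ for $y$ in its support and small $r$. It is in the Kato class if $\beta>1$. If $\beta\leq1$, no non-zero measure $f\sigma$ is weakly form-bounded, because its potential with kernel $|z|^{-s}$ is infinite $f\sigma$-a.e. By Corollary \ref{cor1}, $\sigma$ is admissible exactly when $\beta>\frac12$.

3.~Let $\alpha=2$, and let $\sigma$ be the surface measure of a compact Lipschitz hypersurface or, more generally, of a compact uniformly rectifiable set. It is not weakly form-bounded, but $\rn\sigma<\infty$ \cite{DS}. Theorem \ref{thm2} yields Brownian motion with a weak skewing along any measurable direction field on such a membrane.

4.~Planar Brownian motion hits the four-corner Cantor set and has a local time on it. Nevertheless, by Corollary \ref{cor2}, the length measure of this set is not admissible.
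\end{examples}

The construction of the process starts from the resolvent formula of \cite{K1,KM}. There the gradient of the Green function is replaced by its absolute value. We keep its cancellation and use the non-homogeneous Calder\'on--Zygmund theory of Nazarov, Treil and Volberg. The main difficulty is then the positivity of the resolvent. For $\alpha=2$ it cannot be obtained by mollifying $b$, since already for skew Brownian motion the mollified equations converge to an equation with a different coefficient. We compare instead with a smooth drift built from the solution itself.

In the proof of necessity nothing is assumed about the solution beyond its existence. We use only that its occupation density is non-negative. For a drift of constant direction this gives a one-sided bound on one component of a Riesz transform. The measure in this bound is unknown and depends on the direction. Proposition \ref{prop} turns such bounds into $L^2$ boundedness.

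The suppression of kernels by Lipschitz functions is due to \cite{NTV2}. The passage from pointwise bounds to rectifiability follows the pattern of the work \cite{AHM} on harmonic measure. The explicit forms of our criterion rest on the theorems of Jaye, Nazarov, Reguera and Tolsa \cite{JNRT} and of Nazarov, Tolsa and Volberg \cite{NToV}.

\medskip
\noindent\textbf{Notation.} Balls $B(y,r)$ are closed. $G_\lambda$ is the convolution kernel of $(\lambda+A)^{-1}$, and $K_\lambda:=\nabla G_\lambda$. We abbreviate $G:=G_1$, $K:=K_1$. $C_\infty$ is the space of continuous functions vanishing at infinity. $\mathcal H^{d-1}$ is the Hausdorff measure, $\|\nu\|$ is the total mass of $\nu$, and $\mathcal D:=\{\pm e_1,\dots,\pm e_d\}$.

\medskip
\noindent\textbf{Main results.}

\begin{theorem}\label{thm1}
Let $d\geq2$, $1<\alpha\leq2$, and let $\sigma$ be a Radon measure that charges no polar set of $Z$. The following are equivalent.

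{\rm(\textit{i})} $\sigma$ is admissible.

{\rm(\textit{ii})} $\sigma(E)=0$ for every removable compact set $E$.

{\rm(\textit{iii})} $\sigma$ is concentrated on a countable union of disjoint compact sets $E_k$ with $\rn{\one_{E_k}\sigma}<\infty$.

Moreover, if $E$ is removable, $\sigma(E)>0$ and $x\notin E$, then there are a compact $E'\subset E$ and $e\in\mathcal D$ such that \eqref{sde} with $h=e\one_{E'}$ has no weak solution.
\end{theorem}

\begin{corollary}\label{cor1}
Let $1<\alpha<2$. A Radon measure $\sigma$ charging no polar set is admissible if and only if
\begin{equation}\label{dini}
\int_0^1\Big(\frac{\sigma(B(y,r))}{r^{d-\alpha+1}}\Big)^2\frac{dr}r<\infty\qquad\text{for $\sigma$-a.e.\ }y.
\end{equation}
\end{corollary}

\begin{corollary}\label{cor2}
Let $\alpha=2$, and let $\Gamma$ be a Borel set with $\mathcal H^{d-1}(\Gamma)<\infty$. The measure $\one_\Gamma\mathcal H^{d-1}$ is admissible if and only if $\Gamma$ is $(d-1)$-rectifiable.
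\end{corollary}

The existence part of Theorem \ref{thm1} has the following quantitative form.

\begin{theorem}\label{thm2}
Let $p>\frac d{\alpha-1}$. There is $\delta=\delta(d,\alpha,p)>0$ such that the following holds for every finite measure $\sigma$ with $\rn\sigma\leq\delta$ and every Borel $h$ with $|h|\leq1$.

{\rm(\textit{i})} The operators $\Theta_\lambda$ defined by \eqref{U} below form the resolvent of a conservative Feller semigroup $\Pi_t$. They map bounded Borel functions into $C^{0,\gamma}$, $\gamma:=1-\frac sp$.

{\rm(\textit{ii})} For every starting point, the corresponding Feller process is a weak solution to \eqref{sde}, and for some $C<\infty$
\begin{equation}\label{kr}
\EE\Big[\int_t^\infty e^{-(r-t)}|f(X_r)|\,dL_r\,\Big|\,\mathcal F_t\Big]\leq C\|f\|_{L^p(\sigma)},\qquad t\geq0,\quad f\in L^p(\sigma).
\end{equation}

{\rm(\textit{iii})} Every weak solution satisfying \eqref{kr} with some constant has the law of this Feller process. For such a solution, $\int_0^tb_\varepsilon(X_r)dr\to\int_0^th(X_r)dL_r$ in $L^1$.
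\end{theorem}

\begin{remarks}
1.~Polar sets have to be excluded in Theorem \ref{thm1} because the process does not see them. If $\sigma$ lives on a compact polar set that does not contain $x$, then $X=x+Z$ solves \eqref{sde} with $L=0$.

2.~The last assertion of Theorem \ref{thm2} shows that the drift term is the limit used in \cite{BC,KS}.

3.~Theorem \ref{thm1} does not determine the critical strength of a drift. In particular, every absolutely continuous measure is admissible, and for such drifts the relevant statement is Theorem \ref{thm2}. Unlike in \cite{KM}, our $\delta$ is not explicit. Uniqueness is claimed only in the class \eqref{kr}.
\end{remarks}

The key to necessity is the following analytic statement.

\begin{proposition}\label{prop}
Let $E$ be compact and $x\notin E$. Let $\mu^e$, $e\in\mathcal D$, be finite positive measures on $E$ such that
\begin{equation}\label{pos}
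\rho^e:=G(x-\cdot)+e\cdot K*\mu^e\geq0\quad\text{Lebesgue-a.e.}
\end{equation}
Put $m:=\sum_e\mu^e$ and $f^e:=d\mu^e/dm$. If the set $S:=\{f^e>0\text{ for all }e\in\mathcal D\}$ has positive $m$-measure, then $E$ is not removable.
\end{proposition}

\section{Proof of Theorem \ref{thm2}(\textit{i})}

In this section and the next one, $\sigma$ is finite, $\rn\sigma\leq\delta\leq1$, and $\|\cdot\|_p$ is the norm of $L^p(\sigma)$.

\smallskip
\textbf{1.~}We first define the gradient of a potential on $\sigma$. Parts (a) and (b) of the next lemma use ideas of \cite{MV}.

\begin{lemma}\label{lemT}
Let $f\in L^p(\sigma)$.

{\rm(a)} As $\varepsilon\downarrow0$, $K*(f\sigma)_\varepsilon$ converges weakly in $L^p(\sigma)$ to a limit $Tf$. Both $\|Tf\|_p$ and $\|K*(f\sigma)_\varepsilon\|_p$ are at most $C_p\delta\|f\|_p$.

{\rm(b)} For $\sigma$-a.e.\ $y$,
$$\Omega f(y):=\limsup_{\varepsilon\downarrow0}\sup_{|a|\leq\varepsilon}|K*(f\sigma)_\varepsilon(y+a)-Tf(y)|\leq C\delta|f(y)|.$$

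{\rm(c)} $\rn{\sigma_\varepsilon}\leq C\delta$ for all $\varepsilon>0$.
\end{lemma}

\begin{proof}
(a) Let $|a|\leq\varepsilon$. By \eqref{A1} and \eqref{A2}, the kernel $K_{(\varepsilon)}(z+a)$, where $K_{(\varepsilon)}:=K*\varphi_\varepsilon$, differs from $-c_*R(z)\one_{\varepsilon<|z|\leq1}$ by at most
$$C\varepsilon(\varepsilon+|z|)^{-s-1}+C\big(|z|^{1-s}\wedge|z|^{-d-1}\big).$$
The convolution of this error with $|f|\sigma$ is at most $C\delta$ times the centred maximal function of $f$ with respect to $\sigma$, which is bounded on $L^p(\sigma)$. So (B1) in Appendix \ref{appB} gives
\begin{equation}\label{max}
\Big\|\sup_{\varepsilon>0}\sup_{|a|\leq\varepsilon}|K*(f\sigma)_\varepsilon(\cdot+a)|\Big\|_p\leq C_p\delta\|f\|_p.
\end{equation}
The kernel $K_{(\varepsilon)}$ is odd and bounded by $C|z|^{-s}$. Therefore, for bounded Lipschitz $f$ and $g$, dominated convergence yields
\begin{equation}\label{anti}
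\int g\,K*(f\sigma)_\varepsilon\,d\sigma\to\frac12\iint K(z-z')\big(g(z)f(z')-g(z')f(z)\big)\,\sigma(dz)\sigma(dz').
\end{equation}
Together with \eqref{max}, this proves (a).

(b) If $f$ is bounded and Lipschitz, then, uniformly in $|a|\leq\varepsilon$,
$$K*(f\sigma)_\varepsilon(y+a)-f(y)K*\sigma_\varepsilon(y+a)\to\int K(y-z)(f(z)-f(y))\,\sigma(dz).$$
By (a), the limit equals $Tf-fT1$ a.e. Hence $\Omega f\leq|f|\,\Omega1$. The operator $\Omega$ is sublinear and, by \eqref{max}, bounded on $L^p(\sigma)$. So this inequality extends to all $f\in L^p(\sigma)$.

It remains to prove that $\Omega1\leq C\delta$. Let $y$ be a Lebesgue point of $T1$ to which Lemma \ref{lemD} applies, and let $\varepsilon$ be a doubling radius at $y$. Take $\psi$ with $\one_{B(y,\varepsilon/2)}\leq\psi\leq\one_{B(y,\varepsilon)}$ and $|\nabla\psi|\leq2/\varepsilon$. By \eqref{anti},
$$\int\psi\,T1\,d\sigma=\frac12\iint K(z-z')(\psi(z)-\psi(z'))\,\sigma(dz)\sigma(dz').$$
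The pairs with $z,z'\in B(y,2\varepsilon)$ contribute at most $C\delta\sigma(B(y,\varepsilon))$. The remaining pairs contribute
$$\int\psi(z)\int_{|z'-y|>2\varepsilon}K(z-z')\,\sigma(dz')\sigma(dz)=\big(K*\sigma_\varepsilon(y)+O(\delta)\big)\int\psi\,d\sigma.$$
Since $\sigma(B(y,\varepsilon))\leq C\int\psi\,d\sigma$, we get $K*\sigma_\varepsilon(y)=T1(y)+O(\delta)+o(1)$ along doubling radii. By Lemma \ref{lemD} and \eqref{A2}, passing to arbitrary small $\varepsilon$ and to $y+a$ costs another $O(\delta)$.

(c) The growth bound is preserved by convolution, and $\sigma_\varepsilon\leq C\delta\varepsilon^{s-d}$. By Schur's test, the part $|z|\leq4\varepsilon$ of the kernel $R$ has norm at most $C\delta$ on $L^2(\sigma_\varepsilon)$. For $r\geq4\varepsilon$, the bilinear form of $R_r$ on $L^2(\sigma_\varepsilon)$ is the average, with respect to $\varphi_\varepsilon(a)\varphi_\varepsilon(a')\,da\,da'$, of
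$$\iint R_r(z-z'+a-a')\,g(z+a)f(z'+a')\,\sigma(dz)\sigma(dz').$$
We have $|R_r(z+a-a')-R_r(z)|\leq Cr(r+|z|)^{-s-1}$. So this expression is at most $C\delta\|g(\cdot+a)\|_2\|f(\cdot+a')\|_2$, and the Cauchy--Schwarz inequality completes the proof.
\end{proof}

\textbf{2.~}By scaling, Lemma \ref{lemT} holds with the same constants for $K_\lambda$, $\lambda>0$. Denote the corresponding operator by $T_\lambda$. Fix $\delta$ so small that $C\delta\leq\frac12$ in (b), and that $T_\lambda$ has norm at most $\frac12$ both for $\sigma$ and for all the measures $2\sigma_\varepsilon$.

For bounded Borel $F$ and $f\in L^p(\sigma)$, define
\begin{equation}\label{U}
\begin{gathered}
U_\lambda(F,f):=G_\lambda*(F+w\sigma),\qquad w:=(1+h\cdot T_\lambda)^{-1}(f-h\cdot K_\lambda*F),\\
\Theta_\lambda F:=U_\lambda(F,0).
\end{gathered}
\end{equation}
Equivalently, $u=U_\lambda(F,f)$ is the only function of the form $G_\lambda*(F+w\sigma)$, $w\in L^p(\sigma)$, for which
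$$w+h\cdot Du=f,\qquad Du:=\text{weak-}\lim_{\varepsilon\downarrow0}\nabla u_\varepsilon\ \text{ in }L^p(\sigma).$$
In this sense $(\lambda+A+b\cdot\nabla)u=F+f\sigma$.

By \eqref{A3}, the map $w\mapsto G_\lambda*(w\sigma)$ is bounded from $L^p(\sigma)$ to $C^{0,\gamma}$ and compact from $L^p(\sigma)$ to $C_\infty$. Thus $\Theta_\lambda F\in C^{0,\gamma}$ and $\Theta_\lambda C_\infty\subset C_\infty$. Also, $\Theta_\lambda1=\lambda^{-1}$.

If $u=\Theta_\lambda F$, then $u=G_\kappa*(F+(\kappa-\lambda)u+w\sigma)$ for every $\kappa>0$. The definition of $Du$ does not involve $\lambda$, so we obtain the resolvent identity
$$\Theta_\lambda F=\Theta_\kappa\big(F+(\kappa-\lambda)\Theta_\lambda F\big).$$
For $F\in C_c^\infty$ we have $|K_\lambda*F|\leq\lambda^{-1}\|\nabla F\|_\infty$. Hence, by \eqref{A3},
\begin{equation}\label{strong}
\|\lambda\Theta_\lambda F-\lambda G_\lambda*F\|_\infty\leq C\lambda^{-\gamma/\alpha}\|\sigma\|^{1/p}\|\nabla F\|_\infty\to0\qquad\text{as }\lambda\to\infty.
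\end{equation}

\textbf{3.~}\emph{If $F\geq0$ is the sum of a constant and a function from $C_\infty$, then $u:=\Theta_\lambda F\geq0$.}

We have $|w|\leq|Du|$, where $Du=K_\lambda*F+T_\lambda w$ and $K_\lambda*F$ is continuous. By Lemma \ref{lemT}(b),
$$\eta^\varepsilon(y):=\sup_{|a|\leq\varepsilon}\big(|w(y)|-2|\nabla u_\varepsilon(y+a)|\big)_+\to0\qquad\sigma\text{-a.e.}$$
Since $\eta^\varepsilon\leq|w|$, also $\|\eta^\varepsilon\|_p\to0$. By the definition of $\eta^\varepsilon$,
$$(\lambda+A)u_\varepsilon=F_\varepsilon+(w\sigma)_\varepsilon\geq-2\sigma_\varepsilon|\nabla u_\varepsilon|-(\eta^\varepsilon\sigma)_\varepsilon.$$
Put $h^\varepsilon:=\nabla u_\varepsilon\,(|\nabla u_\varepsilon|^2+\varepsilon^2)^{-\frac12}$, so that $h^\varepsilon\cdot\nabla u_\varepsilon\geq|\nabla u_\varepsilon|-\varepsilon$. Then
$$(\lambda+A+2\sigma_\varepsilon h^\varepsilon\cdot\nabla)u_\varepsilon\geq-g,\qquad g:=(\eta^\varepsilon\sigma)_\varepsilon+2\varepsilon\sigma_\varepsilon.$$

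Apply \eqref{U} to the measure $2\sigma_\varepsilon$, the field $h^\varepsilon$ and the data $(0,g/2\sigma_\varepsilon)$. This gives $v\in C_\infty$ with $(\lambda+A+2\sigma_\varepsilon h^\varepsilon\cdot\nabla)v=g$. By \eqref{A3} and Jensen's inequality,
$$\|v\|_\infty\leq C\|g/\sigma_\varepsilon\|_{L^p(\sigma_\varepsilon)}\leq C\big(\|\eta^\varepsilon\|_p+2\varepsilon\|\sigma\|^{1/p}\big),$$
with $C$ independent of $\varepsilon$.

The function $v$ is smooth. Indeed, $(\lambda+A)v\in L^p(dx)$ because $\sigma_\varepsilon$ is bounded, and so $\nabla v$ is bounded because $p>\frac d{\alpha-1}$. The functions $g$ and $\sigma_\varepsilon h^\varepsilon$ have bounded derivatives of all orders and $\alpha>1$, so iterating the Schauder estimates for $A$ gives $v\in C_b^2$.

Now $u_\varepsilon+v$ is a classical supersolution with a non-negative limit at infinity. It cannot have a negative minimum. Hence $u_\varepsilon\geq-\|v\|_\infty$, and we let $\varepsilon\downarrow0$.

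\smallskip
\textbf{4.~}By Step 3 and $\Theta_\lambda1=\lambda^{-1}$, the operators $\lambda\Theta_\lambda$ are positive contractions of $C_\infty$. By \eqref{strong}, they converge strongly to the identity. The Hille--Yosida theorem yields a Feller semigroup $\Pi_t$ with resolvent $\Theta_\lambda$.

Formula \eqref{U} is continuous under bounded pointwise convergence of $F$ and $f$. Therefore $\Theta_\lambda F=\int_0^\infty e^{-\lambda t}\Pi_tF\,dt$ for all bounded Borel $F$. Taking $F=1$, we see that $\Pi_t$ is conservative. \qed

\section{Proof of Theorem \ref{thm2}(\textit{ii}), (\textit{iii})}

Write $\Theta:=\Theta_1$ and $U:=U_1$. Let $X$ be the Feller process started at $x$.

\smallskip
\textbf{1.~}\emph{The local time.} Let $f\geq0$ be bounded and uniformly continuous. Then
$$\Theta(f\sigma)_\varepsilon=G*(f\sigma)_\varepsilon+G*(w^\varepsilon\sigma),\qquad w^\varepsilon=-(1+h\cdot T)^{-1}\,h\cdot K*(f\sigma)_\varepsilon.$$
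By Lemma \ref{lemT}(a), $w^\varepsilon$ converges weakly to $(1+h\cdot T)^{-1}f-f$. By the compactness of $w\mapsto G*(w\sigma)$, we get $\Theta(f\sigma)_\varepsilon\to U(0,f)$ uniformly.

Lemma \ref{lemC} with $f=1$ now produces a continuous non-decreasing process $L$ satisfying \eqref{L1}. For general $f$ as above, $|(f\sigma)_\varepsilon-f\sigma_\varepsilon|\leq o(1)\sigma_\varepsilon$. Also, $r\mapsto f(X_r)$ has at most countably many discontinuities and $L$ is continuous. So the limit in Lemma \ref{lemC} is $\int_0^te^{-r}f(X_r)dL_r$, and
\begin{equation}\label{pot}
\EE\Big[\int_t^\infty e^{-r}f(X_r)\,dL_r\,\Big|\,\mathcal F_t\Big]=e^{-t}U(0,f)(X_t).
\end{equation}
By the monotone class theorem, \eqref{pot} holds for all bounded Borel $f$. Since $\|U(0,f)\|_\infty\leq C\|f\|_p$, we obtain \eqref{L2} and \eqref{kr}.

\smallskip
\textbf{2.~}\emph{The noise.} Let $v(y):=e^{i\xi\cdot y}$. For the data $F=(1+|\xi|^\alpha)v$ and $f=h\cdot\nabla v$, formula \eqref{U} gives $w=0$, so $U(F,f)=v$. Put $B_t:=\int_0^th(X_r)dL_r$ and $N_t:=e^{-t}v(X_t)$. By \eqref{pot} and the Markov property,
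$$N_t+\int_0^tN_r\big((1+|\xi|^\alpha)\,dr+i\xi\cdot dB_r\big)$$
is a martingale. Integrating by parts, we find that
$$N_t\exp\big((1+|\xi|^\alpha)t+i\xi\cdot B_t\big)=\exp\big(i\xi\cdot(X_t+B_t)+t|\xi|^\alpha\big)$$
is a local martingale. It is bounded on finite time intervals, so it is a martingale. Thus $Z:=X-x+B$ is a symmetric $\alpha$-stable process with increments independent of the past. This proves (\textit{ii}).

\smallskip
\textbf{3.~}\emph{Uniqueness.} For any weak solution and any $v\in C_b^2$, It\^o's formula shows that
\begin{equation}\label{ito}
e^{-t}v(X_t)+\int_0^te^{-r}\big[(1+A)v(X_r)\,dr+(h\cdot\nabla v)(X_r)\,dL_r\big]
\end{equation}
is a martingale bounded in $L^2$.

Assume \eqref{kr}. Take $v=G*(|f|\sigma)_\varepsilon$ in \eqref{ito}. By \eqref{A3} and Lemma \ref{lemT}(a),
\begin{equation}\label{kr2}
\EE\Big[\int_t^\infty e^{-(r-t)}(|f|\sigma)_\varepsilon(X_r)\,dr\,\Big|\,\mathcal F_t\Big]\leq\|v\|_\infty+C\|\nabla v\|_p\leq C\|f\|_p.
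\end{equation}
In particular, $\int_0^\infty e^{-r}\sigma_\varepsilon(X_r)dr$ is bounded in $L^2$. Together with \eqref{L1}, this gives
\begin{equation}\label{conv}
\int_t^\infty e^{-r}(f\sigma)_\varepsilon(X_r)\,dr\to\int_t^\infty e^{-r}f(X_r)\,dL_r\quad\text{in }L^1
\end{equation}
for bounded uniformly continuous $f$. By \eqref{kr} and \eqref{kr2}, it extends to all $f\in L^p(\sigma)$. The same argument on finite intervals, with $f=h$, proves the last assertion of (\textit{iii}).

Let $F\in C_b$, $u=\Theta F=G*(F+w\sigma)$ and $H\in\mathcal F_t$. By \eqref{ito} with $v=u_\varepsilon$,
$$\EE\,\one_Hu_\varepsilon(X_t)=\EE\,\one_H\int_t^\infty e^{-(r-t)}\big[(F_\varepsilon+(w\sigma)_\varepsilon)(X_r)\,dr+(h\cdot\nabla u_\varepsilon)(X_r)\,dL_r\big].$$
By \eqref{kr}, the last term is a bounded linear functional of $h\cdot\nabla u_\varepsilon\in L^p(\sigma)$, and $h\cdot\nabla u_\varepsilon\to-w$ weakly. By \eqref{conv}, it cancels the term with $(w\sigma)_\varepsilon$ in the limit. So $\EE[\int_0^\infty e^{-r}F(X_{t+r})dr\mid\mathcal F_t]=\Theta F(X_t)$. Iterating, we get
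$$\EE\Big[\int_0^\infty\frac{r^k}{k!}e^{-r}F(X_{t+r})\,dr\,\Big|\,\mathcal F_t\Big]=\Theta^{k+1}F(X_t)=\int_0^\infty\frac{r^k}{k!}e^{-r}\Pi_rF(X_t)\,dr$$
for all $k\geq0$. Uniqueness of the Laplace transform and right continuity give $\EE[F(X_{t+r})\mid\mathcal F_t]=\Pi_rF(X_t)$. This determines the law of $X$. \qed

\section{Proof of Proposition \ref{prop} (one-sided bounds)}

Let $P(z):=c(1+|z|^2)^{-\frac{d+\alpha}2}$ have integral $1$. Put $P_t:=t^{-d}P(\cdot/t)$ and $\rho^e_t:=P_t*\rho^e\geq0$. Since $x\notin E$, we have $P_t*G(x-\cdot)\leq C_0$ on $E$ for $0<t\leq1$. Note also that $0\leq f^e\leq1$.

\smallskip
\textbf{1.~}\emph{Antisymmetry at a variable scale.} Call $\Phi:\Rd\to\,]0,1]$ \emph{$\Lambda$-regular} if it is $\frac12$-Lipschitz and $m(B(y,r))\leq\Lambda r^s$ whenever $r\geq\Phi(y)$. For such $\Phi$, put $\rho^e_\Phi(y):=\rho^e_{\Phi(y)}(y)$ and
\begin{gather*}
k(y,z):=K(y-z)\one_{|y-z|>\Phi(y)+\Phi(z)},\\
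q(y,z):=(P_{\Phi(y)}*K)(y-z)-k(y,z).
\end{gather*}
The kernel $k$ is antisymmetric. It vanishes for $|y-z|\leq\Phi(y)$ and equals $K(y-z)$ for $|y-z|>4\Phi(y)$. So, by \eqref{A2},
\begin{equation}\label{q}
|q(y,z)|\leq\frac{C\Phi(y)}{(\Phi(y)+|y-z|)^{s+1}},\qquad\int|q(y,z)|\,m(dz)\leq C\Lambda.
\end{equation}
Let $\chi$ be Lipschitz with $0\leq\chi\leq1$. Then, for every $\eta>0$,
\begin{align*}
\Big|\iint\chi(y)k(y,z)\,\mu^e(dz)\mu^e(dy)\Big|&\leq C\|\nabla\chi\|_\infty\iint_{|y-z|>\Phi(y)}|y-z|^{1-s}\,m(dz)m(dy)\\
&\leq C\|\nabla\chi\|_\infty\|m\|\big(\Lambda\eta+\|m\|\eta^{1-s}\big).
\end{align*}
Consequently,
\begin{equation}\label{basic}
\begin{aligned}
\int\chi\rho^e_\Phi\,d\mu^e\leq{}&C_0\|m\|+C\|\nabla\chi\|_\infty\|m\|\big(\Lambda\eta+\|m\|\eta^{1-s}\big)\\
&+\iint\chi(y)\,e\cdot q(y,z)\,\mu^e(dz)\mu^e(dy).
\end{aligned}
\end{equation}
In particular, taking $\chi=1$,
\begin{equation}\label{basic1}
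\int\rho^e_\Phi\,d\mu^e\leq(C_0+C\Lambda)\|m\|.
\end{equation}

\textbf{2.~}\emph{For $m$-a.e.\ $y\in S$ we have $\sup_{r>0}r^{-s}m(B(y,r))<\infty$.}

Suppose not. By Egorov's theorem, there is a compact $S'\subset S$ with $m(S')>0$ on which this supremum is infinite, all $f^e\geq c>0$, and
\begin{equation}\label{leb}
\frac1{m(B(y,r))}\int_{B(y,r)}|f^e-f^e(y)|\,dm\to0\quad\text{as }r\downarrow0,\text{ uniformly in }y\in S'.
\end{equation}

\smallskip
(a) \emph{Choice of the scale.} Let $\Lambda$ be large. Call $B(z,r)$ \emph{heavy} if $m(B(z,r))\geq\Lambda r^s$. Its radius is then at most $r_\Lambda:=(\|m\|/\Lambda)^{1/s}$. Put
$$\Phi_0(y):=\sup\big\{r-\tfrac12|y-z|:\ B(z,r)\text{ is heavy}\big\}\leq r_\Lambda.$$
This function is $\frac12$-Lipschitz, and $B(y,r)$ is not heavy if $r>\Phi_0(y)$.

Call a heavy ball $B(z,r)$ \emph{dominant} if $\Phi_0(z)\leq2r$. If it is not dominant, there is a heavy $B(z',r')$ with $r'-\frac12|z-z'|>2r$. Then $r'>2r$ and $B(z,3r)\subset B(z',3r')$. As the radii are bounded, the triple of every heavy ball lies in the triple of a dominant ball.

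Each point of $S'$ is the centre of a heavy ball. By the $5r$-covering lemma, there are disjoint dominant balls $B_i=B(z_i,r_i)$ such that $3B_i$ meets $S'$ and the balls $15B_i$ cover $S'$. We have $m(15B_i)\leq\Lambda(15r_i)^s\leq15^sm(B_i)$. Hence a finite union $Y$ of the $B_i$ satisfies $m(Y)\geq\frac1215^{-s}m(S')$. It lies within distance $4r_\Lambda$ of the compact set $S'$, so for large $\Lambda$
\begin{equation}\label{Y}
m(Y\cap S')\geq\tfrac1415^{-s}m(S').
\end{equation}
Let $\Phi:=\Phi_0\vee r_0$, where $r_0>0$ is less than half of each radius occurring in $Y$. Then $\Phi$ is $\Lambda$-regular and $\Phi\leq r_\Lambda$. On $B_i\subset Y$ we have $r_i/2\leq\Phi\leq3r_i$. Therefore
\begin{equation}\label{heavy}
m(B(y,4\Phi(y)))\geq3^{-s}\Lambda\Phi(y)^s,\qquad y\in Y.
\end{equation}

\smallskip
(b) \emph{As $\Lambda\to\infty$, $\rho^e_\Phi/\Lambda\to0$ in $m$-measure on $S$.} The last term in \eqref{basic} is of order $\Lambda$, but it cancels between the directions $e$ and $-e$.

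Put $Q(y):=\Lambda^{-1}\int q(y,z)\,m(dz)$, so that $|Q|\leq C$. By \eqref{q},
$$\frac1\Lambda\int|q(y,z)||f^e(z)-f^e(y)|\,m(dz)\leq C\sum_{j\geq0}\frac{2^{-j}}{m(B^j)}\int_{B^j}|f^e-f^e(y)|\,dm,$$
where $B^j:=B(y,2^j\Phi(y))$. The right-hand side is bounded, and it tends to $0$ at every Lebesgue point of $f^e$. Divide \eqref{basic} by $\Lambda$, let $\Lambda\to\infty$, and then let $\eta\downarrow0$. For fixed $\chi$ we obtain
$$\frac1\Lambda\int\chi\rho^e_\Phi\,d\mu^e\leq\int\chi\,(f^e)^2\,e\cdot Q\,dm+o(1).$$
Add the same inequality for $-e$, with another function $\chi'$, and use $\rho_\Phi^{-e}\geq0$:
$$\limsup_{\Lambda\to\infty}\frac1\Lambda\int\chi\rho^e_\Phi f^e\,dm\leq C\int\big|\chi\,(f^e)^2-\chi'(f^{-e})^2\big|\,dm.$$
Choosing $\chi$ and $\chi'$ close in $L^1(m)$ to $(f^{-e})^2$ and $(f^e)^2$, respectively, we conclude that
$$\int(f^{-e})^2f^e\,\big(1\wedge\rho^e_\Phi/\Lambda\big)\,dm\to0.$$

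\smallskip
(c) \emph{Blow-up.} By (b) and \eqref{Y}, there are $\Lambda_n\to\infty$ and points $y_n$ in the corresponding sets $Y\cap S'$ such that, with $t_n:=\Phi(y_n)\to0$,
$$\rho^e_{t_n}(y_n)/\Lambda_n\to0\qquad\text{for all }e\in\mathcal D.$$
Define $m_n(\cdot):=m(y_n+t_n\,\cdot)/(\Lambda_nt_n^s)$. Then $m_n(B(0,r))\leq r^s$ for $r\geq1$, and $m_n(B(0,4))\geq3^{-s}$ by \eqref{heavy}. A subsequence converges vaguely to a measure $m_\infty\neq0$ with $m_\infty(B(0,r))\leq Cr^s$ for $r\geq1$.

Let $\psi\in C_c^\infty$ and $\psi_n:=\psi((\cdot-y_n)/t_n)$. For large $n$ we have $\psi_n(x)=0$ and $|(1+A)\psi_n|\leq C_\psi t_n^{d-\alpha}P_{t_n}(\cdot-y_n)$. Since $(1+A)\rho^e=\delta_x+\partial_e\mu^e$ and $\rho^e\geq0$,
$$\Big|\int(\partial_e\psi)\Big(\frac{z-y_n}{t_n}\Big)\mu^e(dz)\Big|=t_n\Big|\int\rho^e\,(1+A)\psi_n\,dz\Big|\leq C_\psi t_n^s\rho^e_{t_n}(y_n).$$
Divide by $\Lambda_nt_n^s$. By \eqref{leb}, we may replace $\mu^e$ by $f^e(y_n)m$ at the cost of $o(1)$. As $f^e(y_n)\geq c$, it follows that $\int\partial_e\psi\,dm_\infty=0$ for all $e\in\mathcal D$. So $m_\infty$ is a positive multiple of the Lebesgue measure. This contradicts its growth bound, because $s<d$.

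\smallskip
\textbf{3.~}\emph{For $m$-a.e.\ $y\in S$ and all $e$ we have $\sup_{0<t\leq1}\rho^e_t(y)<\infty$.}

If $y\in E$ and $m(B(y,r))\leq\Lambda r^s$ for all $r$, then \eqref{A2} gives
\begin{equation}\label{trunc}
\Big|\rho^e_t(y)-\int_{|y-z|>t}e\cdot K(y-z)\,\mu^e(dz)\Big|\leq C_0+C\Lambda,\qquad0<t\leq1.
\end{equation}
Suppose the assertion fails for some $e$. By Step 2, there are $\Lambda$ and a compact $S'\subset S\cap E$ with $\mu^e(S')>0$, on which this growth bound holds and $\limsup_{t\downarrow0}\rho^e_t=\infty$.

Fix $M>0$. By \eqref{trunc} and Lemma \ref{lemD}, for $\mu^e$-a.e.\ $y\in S'$ there are arbitrarily small $t$ such that
$$\rho^e_t(y)\geq M,\qquad\mu^e(B(y,t))\leq2^{d+1}\mu^e(B(y,t/2)).$$
By the Vitali covering theorem for Radon measures, we can select finitely many disjoint balls $B(y_i,t_i)$ of this kind, with $t_i\leq1$ and total $\mu^e$-measure at least $\frac12\mu^e(S')$. Put
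$$\Phi:=1\wedge\max\Big\{\tfrac12\dist(\cdot,S'),\ \tfrac12\max_i(t_i-|\cdot-y_i|),\ \tfrac14\min_it_i\Big\}.$$
This function is $\Lambda'$-regular with $\Lambda':=3^s\Lambda\vee\|m\|$, which does not depend on $M$.

For $y\in B(y_i,t_i/2)$ we have $t_i/4\leq\Phi(y)\leq t_i/2$. Hence $P_{\Phi(y)}(y-\cdot)\geq cP_{t_i}(y_i-\cdot)$, and so $\rho^e_\Phi(y)\geq cM$. Now \eqref{basic1} gives
$$cM\,2^{-d-2}\mu^e(S')\leq(C_0+C\Lambda')\|m\|,$$
which is false for large $M$.

\smallskip
\textbf{4.~}\emph{$L^2$ boundedness.} Combine Steps 2 and 3 with $\rho^e_t\geq0$, \eqref{trunc} and the last estimate in \eqref{A1}. We obtain $\Lambda$ and a compact $S'\subset S\cap E$ with $m(S')>0$ such that, for all $y\in S'$, $r>0$ and $e\in\mathcal D$,
\begin{equation}\label{good}
m(B(y,r))\leq\Lambda r^s,\qquad|e\cdot R_r*\mu^e(y)|\leq\Lambda,\qquad f^e(y)\geq\Lambda^{-1}.
\end{equation}
Fix $e$ and $\varepsilon>0$. Put $\Psi:=\dist(\cdot,S')+\varepsilon$ and
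$$k_\Psi(y,z):=\frac{e\cdot(y-z)}{\big(|y-z|^2+\Psi(y)\Psi(z)\big)^{\frac{s+1}2}}.$$
We check the hypotheses of (B2) in Appendix \ref{appB}. First, $\mu^e(B(y,r))\leq\Lambda(r+\Psi(y))^s$ for all $y$ and $r$. Next, $|y-z|^2+\Psi(y)\Psi(z)\asymp(|y-z|+\Psi(y)+\Psi(z))^2$, which gives the size and gradient bounds. Finally, let $y_0\in S'$ be nearest to $y$, and let $t:=\Psi(y)$. Then
$$|k_\Psi(y,z)-e\cdot R_{2t}(y_0-z)|\leq Ct(t+|y_0-z|)^{-s-1}.$$
By \eqref{good}, this gives $|\int k_\Psi(y,z)\,\mu^e(dz)|\leq C\Lambda$.

So $k_\Psi$ is bounded on $L^2(\mu^e)$, uniformly in $\varepsilon$. On $S'\times S'$ it differs from $e\cdot R_\varepsilon(y-z)$ by at most $C\varepsilon(\varepsilon+|y-z|)^{-s-1}$, and this error is handled by Schur's test. On $S'$ the measures $\mu^e$ and $m$ are comparable. Hence every component of $R_\varepsilon$ is bounded on $L^2(\one_{S'}m)$, uniformly in $\varepsilon$. Thus $\rn{\one_{S'}m}<\infty$, and $E$ is not removable by (B3). \qed

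\section{Proof of Theorem \ref{thm1}}

\textbf{1.~}\emph{A solution produces a one-sided bound.} Let $E$ be compact with $\sigma(E)>0$, and let $e\in\mathcal D$. Suppose that \eqref{sde} has a weak solution for $h=e\one_E$. Put $L^E_t:=\int_0^t\one_E(X_r)dL_r$.

We claim that $L^E$ does not vanish identically with probability one. Otherwise $X=x+Z$. Since $\sigma$ charges no polar set, $G*(\one_E\sigma)$ is finite $\sigma$-a.e. Lusin's theorem and the continuity principle for potentials give a compact $\tilde E\subset E$ such that $\nu:=\one_{\tilde E}\sigma\neq0$ and $G*\nu\in C_\infty$. By Lemma \ref{lemC}, $\int_0^t\nu_\varepsilon(X_r)dr$ converges to a continuous process $\tilde L$ with
$$\EE\int_0^\infty e^{-r}d\tilde L_r=G*\nu(x)>0.$$
The measure $d\tilde L$ is carried by $\{r:X_r\in\tilde E\}$, and $d\tilde L\leq dL$ by \eqref{L1}. So $L^E\geq\tilde L$, a contradiction.

Let $\zeta:=\inf\{t:L^E_t\geq1\}$, and define a measure $\mu$ by
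$$\int f\,d\mu:=\EE\int_0^\zeta e^{-r}f(X_r)\,dL^E_r.$$
It is finite, non-zero and carried by $E$. By \eqref{L2}, $\mu\ll\sigma$. Apply \eqref{ito} to $v=G*g$ with $0\leq g\in C_c^\infty$, and stop at $\zeta$. Dropping the non-negative terms that contain $v$ and $g$, we get
$$\int G(x-y)g(y)\,dy=v(x)\geq\int e\cdot\nabla v\,d\mu=-\int g\;e\cdot K*\mu\,dy.$$
So $\mu$ satisfies \eqref{pos}.

\smallskip
\textbf{2.~}\emph{The last assertion, and {\rm(\textit{i})}$\Rightarrow${\rm(\textit{ii})}.} Let $E$ be removable, $\sigma(E)>0$ and $x\notin E$. Suppose that a weak solution exists for every $h=e\one_{E'}$ with $E'\subset E$ compact and $e\in\mathcal D$.

Enumerate $\mathcal D$ and apply Step 1 to the directions one after another, starting with the set $E$. Having obtained $\mu^e$ on the current set, replace this set by a compact subset of positive $\sigma$-measure on which $d\mu^e/d\sigma>0$. After $2d$ steps, all the densities are positive on a common set of positive $\sigma$-measure. By Proposition \ref{prop}, $E$ is not removable, a contradiction.

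This proves the last assertion. Applying it to $\sigma'$ gives (\textit{i})$\Rightarrow$(\textit{ii}).

\smallskip
\textbf{3.~}{\rm(\textit{ii})}$\Rightarrow${\rm(\textit{iii})}. We use the minimax argument of Rainwater \cite{Ra}. Let $E$ be compact with $\sigma(E)>0$, and let $\mathcal M(E)$ be the convex, weak-$*$ compact set from (B3).

Suppose that $\one_E\sigma$ is singular with respect to every $\nu\in\mathcal M(E)$. Then, for each such $\nu$, the infimum of $\int f\,d\nu+\int_E(1-f)\,d\sigma$ over continuous $f:E\to[0,1]$ is $0$. By the minimax theorem, there are such functions $f_n$, $n\geq1$, with
$$\sup_{\nu\in\mathcal M(E)}\int f_n\,d\nu+\int_E(1-f_n)\,d\sigma\leq2^{-n-2}\sigma(E).$$
The compact set $\bigcap_n\{f_n\geq\frac12\}$ has $\sigma$-measure at least $\frac12\sigma(E)$ and is null for every $\nu\in\mathcal M(E)$. By (B3) it is removable, contrary to (\textit{ii}).

Therefore $E$ contains a compact $E'$ with $\sigma(E')>0$ and $\one_{E'}\sigma\leq C\nu$ for some $\nu\in\mathcal M(E)$. In particular, $\rn{\one_{E'}\sigma}<\infty$. A maximal disjoint family of such sets is countable and carries $\sigma$.

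\smallskip
\textbf{4.~}{\rm(\textit{iii})}$\Rightarrow${\rm(\textit{i})}. Put $\sigma_k:=\one_{E_k}\sigma$. The operators $f\mapsto R_\varepsilon*(f\sigma_l)$ map $L^2(\sigma_l)$ to $L^2(\sigma_k)$ with norm at most some $C_{kl}<\infty$ independent of $\varepsilon$. For $k=l$ this is the hypothesis, and for $k\neq l$ it holds because $\dist(E_k,E_l)>0$.

Let $\sigma':=\sum_kc_k\sigma_k$ with $c_k>0$. Then
$$\rn{\sigma'}\leq\sum_kc_k\rn{\sigma_k}+\sum_{k,l}\sqrt{c_kc_l}\,C_{kl}.$$
If $c_k$ are small and decrease fast enough, then $\sigma'$ is finite and $\rn{\sigma'}\leq\delta$. It has the same null sets as $\sigma$, and Theorem \ref{thm2} applies. \qed

\section{Proof of Corollaries \ref{cor1} and \ref{cor2}}

Observe first that if $\sigma$ is carried by countably many Borel sets $N_k$ with $\rn{\one_{N_k}\sigma}<\infty$, then Theorem \ref{thm1}(\textit{ii}) holds. Indeed, by (B3), a removable set is null for each measure $\one_{N_k}\sigma$.

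\smallskip
\textbf{1.~}Let $\alpha<2$. If $\sigma$ is admissible, then by Theorem \ref{thm1}(\textit{iii}) and (B4), each $\one_{E_k}\sigma$ satisfies \eqref{dini}. At $\sigma$-a.e.\ $y\in E_k$ we have $\sigma(B(y,r))\leq2\sigma(E_k\cap B(y,r))$ for small $r$. So $\sigma$ satisfies \eqref{dini}.

Conversely, assume \eqref{dini}. Let $N_k$ be the set of $y\in B(0,k)$ at which the integral in \eqref{dini} is at most $k$. These sets carry $\sigma$, and $\rn{\one_{N_k}\sigma}<\infty$ by (B4). \qed

\smallskip
\textbf{2.~}Let $\alpha=2$. Polar sets have Hausdorff dimension at most $d-2$, so $\sigma=\one_\Gamma\mathcal H^{d-1}$ does not charge them. If $\sigma$ is admissible, then each $\Gamma\cap E_k$ is rectifiable by (B5), and hence so is $\Gamma$.

Conversely, a rectifiable set is covered, up to an $\mathcal H^{d-1}$-null set, by countably many Lipschitz graphs. By (B5), the restriction of $\sigma$ to each of them has finite $\rn\cdot$. \qed

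\appendix

\section{Pointwise bounds on $\nabla(\lambda+A)^{-1}$}

We have $K_\lambda(z)=\lambda^{s/\alpha}K(\lambda^{1/\alpha}z)$. The kernel $K$ is odd and, for some $c_*>0$,
\begin{equation}\label{A1}
\begin{gathered}
|K(z)|\leq C\big(|z|^{-s}\wedge|z|^{-d-1}\big),\qquad|\nabla K(z)|\leq C|z|^{-s-1},\\
|K(z)+c_*R(z)|\leq C|z|^{1-s}.
\end{gathered}
\end{equation}
To see this, let $p^{(n)}_t$ be the radial profile of the density of $Z_t$ in dimension $n$. By subordination, $\nabla p_t^{(n)}(|z|)=-2\pi z\,p_t^{(n+2)}(|z|)$. Also, $p_t^{(n)}(r)\leq C(t^{-n/\alpha}\wedge tr^{-n-\alpha})$. Integration against $e^{-t}dt$ gives the first two bounds. By scaling, $\int_0^\infty\nabla p^{(d)}_t\,dt=-c_*R$, so the third bound follows from $1-e^{-t}\leq t^{1/\alpha}$.

If $\psi$ is $\varphi$ or $P$, $\psi_t=t^{-d}\psi(\cdot/t)$ and $|a|\leq t$, then
\begin{equation}\label{A2}
\big|(K*\psi_t)(z+a)-K(z)\one_{|z|>t}\big|\leq Ct(t+|z|)^{-s-1}.
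\end{equation}
For $|z|\leq4t$ both terms are $O(t^{-s})$. For $|z|>4t$, split the convolution at distance $|z|/2$ from the origin. In the inner part use the bound on $\nabla K$ and the first moment of $\psi$, which is finite since $\alpha>1$. The outer part is $O(t^\alpha|z|^{-s-\alpha})$.

Let $\sigma(B(y,r))\leq r^s$ for all $y,r$, and let $p>s$, $\gamma=1-\frac sp$. Then
\begin{equation}\label{A3}
\begin{gathered}
\|G_\lambda(x-\cdot)\|_{L^{p'}(\sigma)}\leq C\lambda^{-\gamma/\alpha},\\
\|G_\lambda(x-\cdot)-G_\lambda(x'-\cdot)\|_{L^{p'}(\sigma)}\leq C|x-x'|^\gamma.
\end{gathered}
\end{equation}
Indeed, $G_\lambda(z)=\int_{|z|}^\infty|K_\lambda(re_1)|\,dr$. By Minkowski's inequality, the first norm is at most $\int_0^\infty|K_\lambda(re_1)|\,\sigma(B(x,r))^{1/p'}dr$. If $\sigma$ is finite, this also tends to $0$ as $|x|\to\infty$. For the second norm, put $\ell:=|x-x'|$. The same argument bounds the contribution of $B(x,2\ell)$ by $C\int_0^{3\ell}r^{-s/p}dr$. Outside this ball, the difference is at most $C\ell|x-\cdot|^{-s}$.

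\section{Singular integrals with non-doubling measures}\label{appB}

We use the following published results.

\smallskip
(B1) \cite{NTV1} If $\rn\sigma\leq\delta$ and $1<p<\infty$, then $f\mapsto\sup_\varepsilon|R_\varepsilon*(f\sigma)|$ has norm at most $C_p\delta$ on $L^p(\sigma)$.

\smallskip
(B2) Let $\mu$ be finite, let $\Psi$ be $1$-Lipschitz with $\inf\Psi>0$, and let $\mu(B(y,r))\leq\Lambda(r+\Psi(y))^s$ for all $y,r$. Put $\varrho:=|y-z|+\Psi(y)+\Psi(z)$. Let $k(y,z)$ be an antisymmetric Lipschitz kernel with
$$|k|\leq\Lambda\varrho^{-s},\qquad|\nabla k|\leq\Lambda\varrho^{-s-1},\qquad\sup_y\Big|\int k(y,z)\,\mu(dz)\Big|\leq\Lambda.$$
Then its norm on $L^2(\mu)$ is at most $C(d,s,\Lambda)$. This is the $T1$ theorem for suppressed kernels \cite{NTV2}. It is the case $b_1=b_2=1$ of the $Tb$ theorem of \cite{HM}, with dominating function $\Lambda(r+\Psi(y))^s$; weak boundedness holds by antisymmetry.

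\smallskip
(B3) For compact $E$, let $\mathcal M(E)$ be the set of positive measures $\nu$ on $E$ such that $\nu(B(y,r))\leq r^s$ for all $y,r$ and $|R*\nu|\leq1$ Lebesgue-a.e. Every $\nu\in\mathcal M(E)$ has $\rn\nu<\infty$. The following are equivalent: $E$ is not removable; $\mathcal M(E)\neq\{0\}$; $E$ supports some $\nu\neq0$ with $\rn\nu<\infty$. See \cite{To,V} for $\alpha=2$, and \cite{Pr,JNRT} for $\alpha<2$.

\smallskip
(B4) \cite[Theorem 1.1]{JNRT} Let $d-1<s<d$. A non-atomic Radon measure $\nu$ has $\rn\nu<\infty$ if and only if there is $C$ such that, for all cubes $Q$,
$$\int_Q\int_0^\infty\Big(\frac{\nu(Q\cap B(y,r))}{r^s}\Big)^2\frac{dr}r\,\nu(dy)\leq C\nu(Q).$$

\smallskip
(B5) Let $s=d-1$. If $\mathcal H^{d-1}(\Gamma)<\infty$ and $\rn{\one_\Gamma\mathcal H^{d-1}}<\infty$, then $\Gamma$ is rectifiable \cite{NToV} (for $d=2$ this is the David--L\'eger theorem). If $\Gamma$ is a Lipschitz graph, then $\rn{\one_\Gamma\mathcal H^{d-1}}<\infty$; see \cite{DS}.

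\smallskip
We also need a standard fact. Call $t=2^{-j}$ a \emph{doubling radius} of $\mu$ at $y$ if $\mu(B(y,t))\leq2^{d+1}\mu(B(y,t/2))$.

\begin{lemma}\label{lemD}
Let $\mu$ be finite. For $\mu$-a.e.\ $y$ there are arbitrarily small doubling radii. Let $y$ be such a point, with $\mu(B(y,r))\leq\Lambda r^s$ for all $r$. For small $t$, let $t'$ be the least doubling radius with $t'\geq t$. Then $t'\to0$ as $t\to0$, and
$$\int_{t<|y-z|\leq t'}|y-z|^{-s}\,\mu(dz)\leq C\Lambda.$$
\end{lemma}

\begin{proof}
If all small dyadic radii are non-doubling at $y$, then $\mu(B(y,r))=O(r^{d+1})$. This happens only on a $\mu$-null set. The dyadic radii in $[t,t'[$ are non-doubling, so $r^{-s}\mu(B(y,r))$ decreases geometrically as $r$ runs through them downwards. Summing over dyadic annuli gives the bound.
\end{proof}

\section{Convergence of additive functionals}

The following argument is classical; compare \cite{BC}.

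\begin{lemma}\label{lemC}
Let $X$ be a conservative Feller process with resolvent $\Theta$ at $\lambda=1$. Let $a_n\geq0$ be bounded Borel functions such that $\Theta a_n\to v$ uniformly. Then $J^n_t:=\int_0^te^{-r}a_n(X_r)dr$ converges in $L^2$, uniformly in $t\in[0,\infty]$, to a continuous non-decreasing process $J$. Moreover, $\EE[J_\infty-J_t\mid\mathcal F_t]=e^{-t}v(X_t)$.
\end{lemma}

\begin{proof}
Put $g:=a_n-a_k$. By the Markov property,
$$\EE(J^n_\infty-J^k_\infty)^2=2\,\EE\int_0^\infty e^{-2r}(g\,\Theta g)(X_r)\,dr\leq2\|\Theta g\|_\infty\|\Theta(a_n+a_k)\|_\infty\to0.$$
Since $J^n_t=\EE[J^n_\infty\mid\mathcal F_t]-e^{-t}\Theta a_n(X_t)$, the assertion follows from Doob's inequality.
\end{proof}

\end{document}
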